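\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[The Sample Complexity of Dense Constraint Problems]{The Sample Complexity of Dense Constraint Problems over Arbitrary Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many variables of a dense constraint problem have to be sampled in order to estimate its optimum within an additive error $\varepsilon$. For fixed arity and alphabet we show that the answer is $\Theta(\varepsilon^{-2})$. The best upper bound known to us was $O(\varepsilon^{-4})$, even for Max-Cut. For fixed arity and an alphabet of size $q$, we prove that every estimator needs $\Omega(\varepsilon^{-2}\log^2 q)$ variables, and that the optimum of the sampled instance matches this bound up to a factor $O(\log^2(1/\varepsilon))$.

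The upper bounds come from a fixed point argument, which bounds a Hausdorff distance between sets of attainable values by a supremum over test functions. The method also improves the rate in the First Sampling Lemma for the cut norm from $k^{-1/4}$ to the optimal $k^{-1/2}$. For binary constraints it extends to arbitrary weights, and hence to sparse graphs.
\end{abstract}

\maketitle

\section{Introduction}

The optimum of a large, dense constraint problem can be estimated from a very small part of the input. One picks some variables at random, solves the instance which they induce, and reports its normalized optimum. The number of variables needed for an additive error $\varepsilon$ does not depend on the size of the instance \cite{GGR98,FK99,AFKK03}. For the cut norm this fact is known as the First Sampling Lemma, a basic tool in the theory of graph limits \cite{BCLSV08,Lov12}.

Estimating the value of one fixed assignment already takes on the order of $\varepsilon^{-2}$ variables. The optimum is more delicate, since the assignment is chosen after the sample has been seen. Alon, Fernandez de la Vega, Kannan and Karpinski \cite{AFKK03} proved that $O(\varepsilon^{-4}\log(1/\varepsilon))$ variables suffice, and the logarithm was later removed \cite{RV07,MS08}. To our knowledge, the gap between $\varepsilon^{-2}$ and $\varepsilon^{-4}$ has remained open, even for Max-Cut. A second question is how the sample must grow with the size $q$ of the alphabet. This is the main parameter in applications to two-prover games \cite{BHHS11,AIM14}.

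In this paper we answer both questions. Let $k^*(q,r,\varepsilon)$ be the least number of sampled variables from which the optimum of every instance of arity $r$ can be estimated within $\varepsilon$, by any procedure. We prove (Theorem~\ref{thm:main}) that
\[
 c\,\frac{\ln^2 q}{\varepsilon^2}\ \le\ k^*(q,r,\varepsilon)\ \le\
 C\,\frac{r^3}{\varepsilon^2}\,\min\bigl\{q\ln q,\ \ln^2 q\cdot\ln^2(r/\varepsilon)\bigr\}
\]
with absolute constants $c,C>0$. For fixed arity, the sample complexity is thus $\Theta(\varepsilon^{-2})$ when $q$ is fixed and $\Theta(\log^2q)$ when $\varepsilon$ is fixed. When both parameters vary, a factor $O(\log^2(1/\varepsilon))$ remains between our bounds.

The upper bound holds in a stronger form. Every assignment of the sample can be matched by an assignment of the whole instance, and conversely, so that many objectives are preserved simultaneously (Theorem~\ref{thm:sampling}). This covers problems with side constraints, such as bisection. It also gives the optimal rate for the cut norm (Corollary~\ref{cor:cut}). For binary constraints over a fixed alphabet we can even drop density: in a graph of average degree $\Delta$, keeping each vertex with probability $p$ changes the normalized optimum by $O((p\Delta)^{-1/2})$ in expectation (Theorem~\ref{thm:weights}).

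\medskip\noindent\textbf{Synopsis.}
We first explain the difficulty and the idea of the proof for quadratic objectives (Section~\ref{sec:motivation}). We then define constraint problems and a distance between distributions on their variables (Section~\ref{sec:profiles}). We bound this distance by test functions (Section~\ref{sec:dual}) and estimate the bound for a random sample (Section~\ref{sec:sampling}). Afterwards we prove the lower bounds (Section~\ref{sec:lower}) and treat arbitrary weights (Section~\ref{sec:weights}). Related and future work are discussed at the end (Section~\ref{sec:conclusion}).

\medskip\noindent\textbf{Notation.}
We write $[k]=\{1,\dots,k\}$, and $\D(X)$ for the set of probability distributions on a finite set $X$. The letters $c,C$ denote positive absolute constants. For a function $h\colon V\times A\to\R$ on finite sets we put
\[
 \widehat h(v):=\max_{a\in A}h(v,a).
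\]
Note that $|\widehat h(v)-\widehat{h'}(v)|\le\max_a|h(v,a)-h'(v,a)|$. Throughout, $\zeta_1,\zeta_2,\dots$ are independent uniform signs.

We use four standard facts. The first three can be found in \cite{Ver18}, and the last is due to Kakutani \cite{Kak41}.
\begin{itemize}
\item[(F1)] If $\E e^{\lambda Z_i}\le e^{\lambda^2s^2/2}$ for all $\lambda\in\R$ and $i\in[N]$, then $\E\max_iZ_i\le s\sqrt{2\ln N}$.
\item[(F2)] (Sudakov--Fernique) If two centered Gaussian processes satisfy $\E(X_i-X_j)^2\le\E(Y_i-Y_j)^2$ for all $i,j$, then $\E\sup_iX_i\le\E\sup_iY_i$.
\item[(F3)] (Bounded differences) Suppose that a function of $k$ independent random variables changes by at most $b$ when one argument is changed. Then it exceeds its mean by $t$ with probability at most $\exp(-2t^2/(kb^2))$.
\item[(F4)] A correspondence from a nonempty compact convex subset of $\R^n$ to itself has a fixed point if its graph is closed and its values are nonempty and convex.
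\end{itemize}

\section{Motivation}\label{sec:motivation}

\subsection{Overfitting a Sample}
Suppose that each variable has a type $\sigma\in\{-1,1\}$, both types being equally frequent, and has to receive a label $a\in\{-1,1\}$. An ordered pair of labeled variables $(\sigma,a)$, $(\sigma',a')$ earns $(aa'+\sigma a)/2$. If $m$ is the average of $a$ and $u$ is the average of $\sigma a$, the average payoff is $(m^2+u)/2$. Since $|m|+|u|\le1$, the optimum is $1/2$.

In a sample of $k$ variables the average type $\bar\sigma$ is typically of order $k^{-1/2}$. Labeling every variable with the sign of $\bar\sigma$ earns $(1+|\bar\sigma|)/2$. The optimum of the sample is therefore too large by an amount of order $k^{-1/2}$, although we have only chosen between two assignments.

In general there are exponentially many assignments to choose from. The known proofs reduce them to about $\exp(\varepsilon^{-2})$ essentially different ones. A union bound over these, at accuracy $\varepsilon$, then needs $\varepsilon^{-4}$ variables.

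\subsection{Extending an Assignment by a Fixed Point}
Consider a quadratic objective with a symmetric kernel $W$. Let $\mu$ be the distribution of the variables and $\mu_S$ the empirical distribution of a sample. Given an assignment $x$ of the sample, we look for an assignment $g$ of all variables which is nearly as good. Both take values in $[-1,1]$. The difference of their values is
\[
 \int xh\,d\mu_S-\int gh\,d\mu,
 \quad\text{where}\quad
 h(v)=\int W(v,u)x(u)\,d\mu_S(u)+\int W(v,u)g(u)\,d\mu(u).
\]
We would like $g$ to be the sign of $h$. As $h$ depends on $g$, this is a fixed point condition, and it can be met by allowing fractional values where $h$ vanishes. The difference is then at most $\int|h|\,d(\mu_S-\mu)$.

This is an ordinary sampling error for a Lipschitz function of $h$, and $h$ depends linearly on the two assignments. Such errors can be bounded by a comparison inequality, with no union bound over assignments. The remaining obstacle is that $h$ itself depends on the sample. We deal with it in Section~\ref{sec:sampling}.

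\section{Constraint Problems and Their Profiles}\label{sec:profiles}

We fix a finite set $V$ of variables, an alphabet $A$ of size $q\ge2$ and an arity $r\ge2$. It is convenient to allow weighted variables and randomized labels.

\begin{definition}[Payoff, Assignment, Optimum]
A \emph{payoff} is a function $K\colon(V\times A)^r\to[-1,1]$, and an \emph{assignment} is a function $g\colon V\to\D(A)$. For $\mu\in\D(V)$ let $\mu\otimes g$ be the distribution $(v,a)\mapsto\mu(v)g(v)(a)$. We define
\[
 \val_K(\mu,g):=\int K\,d(\mu\otimes g)^r,
 \qquad
 \opt_K(\mu):=\max_g\val_K(\mu,g).
\]
\end{definition}

A sequence $S=(s_1,\dots,s_k)$ in $V$ has an empirical distribution $\mu_S$. We call $S$ a \emph{$k$-sample from $\mu$} if its entries are independent with law $\mu$. The \emph{instance induced by $S$} is the table of the numbers $K((s_{i_1},a_1),\dots,(s_{i_r},a_r))$, indexed by $([k]\times A)^r$. For $k\ge r$, its optimum in the usual combinatorial sense is
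\[
 \opt^\circ_K(S):=\max_{x\in A^k}\ \frac{(k-r)!}{k!}\sum_{i_1,\dots,i_r\text{ distinct}}
 K\bigl((s_{i_1},x_{i_1}),\dots,(s_{i_r},x_{i_r})\bigr).
\]
We use the same notation for subsets of $V$. The two notions of optimum differ very little.

\begin{lemma}[Rounding]\label{lem:round}
The number $\opt_K(\mu_S)$ is determined by the induced instance. For $k\ge r$ we have $|\opt_K(\mu_S)-\opt_K^\circ(S)|\le r^2/k$.
\end{lemma}

\begin{proof}
For $y\colon[k]\to\D(A)$ and $(i_1,\dots,i_r)\in[k]^r$, consider the expected payoff when the labels are drawn independently from $y(i_1),\dots,y(i_r)$. Let $F(y)$ be its average over all tuples, and $F^\circ(y)$ its average over tuples with distinct entries. A random tuple has a repetition with probability at most $r^2/(2k)$, so $|F-F^\circ|\le r^2/k$.

The function $F^\circ$ is affine in each $y(i)$. Its maximum is thus attained at a deterministic labeling and equals $\opt^\circ_K(S)$. Moreover $F(y)=\val_K(\mu_S,g)$, where $g(v)$ is the average of the $y(i)$ with $s_i=v$. Every assignment on the support of $\mu_S$ arises in this way, so $\max F=\opt_K(\mu_S)$.
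\end{proof}

To handle several objectives at once, we compare the sets of values which assignments can attain.

\begin{definition}[Profile Distance]
Let $\cK$ be a finite nonempty set of payoffs. The \emph{profile} of $\mu\in\D(V)$ is the compact set
\[
 \Pi_\cK(\mu):=\bigl\{(\val_K(\mu,g))_{K\in\cK}\mid g\colon V\to\D(A)\bigr\}\subseteq\R^\cK.
\]
The \emph{profile distance} $d_\cK(\mu,\nu)$ is the Hausdorff distance of $\Pi_\cK(\mu)$ and $\Pi_\cK(\nu)$ in the maximum norm.
\end{definition}

This is a pseudometric on $\D(V)$, and $|\opt_K(\mu)-\opt_K(\nu)|\le d_\cK(\mu,\nu)$ for all $K\in\cK$. Using the same assignment on both sides gives
\begin{equation}\label{eq:tv}
 d_\cK(\mu,\nu)\le r\sum_{v\in V}|\mu(v)-\nu(v)|.
\end{equation}

\begin{example}[Cuts and Bisections]\label{ex:bisection}
Let $U$ be the adjacency matrix of a graph on $V$ and let $A=\{0,1\}$. The payoff $K_1((u,a),(v,b))=U(u,v)|a-b|$ describes Max-Cut. For bisections we add $K_2((u,a),(v,b))=a$ and optimize $\val_{K_1}$ subject to $\val_{K_2}=1/2$. An imbalance $\delta$ can be repaired by relabeling a mass $\delta$, which changes $\val_{K_1}$ by at most $2\delta$. Hence the maximum bisections of $\mu$ and $\nu$ differ by at most $3d_{\{K_1,K_2\}}(\mu,\nu)$, and so do the minimum bisections.
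\end{example}

\begin{example}[Cut Norm]\label{ex:cut}
Let $U\colon V^2\to[-1,1]$, $A=\{0,1\}^2$ and $K((u,(a,b)),(v,(a',b')))=ab'U(u,v)$. The profile consists of the numbers $\iint U(u,v)f(u)f'(v)\,d\mu(u)\,d\mu(v)$ with $f,f'\colon V\to[0,1]$. The largest absolute value among them is the \emph{cut norm} of $U$ with respect to $\mu$. The cut norms for $\mu$ and $\nu$ thus differ by at most $d_{\{K\}}(\mu,\nu)$.
\end{example}

\section{Bounding the Profile Distance by Test Functions}\label{sec:dual}

The profile distance asks us to answer every assignment with another one. We now bound it by an expression in which $\mu$ and $\nu$ are compared through integrals of test functions. Let $\overline\cK$ be the convex hull of the payoffs $\pm K$ with $K\in\cK$.

\begin{definition}[Field]
For $L\in\overline\cK$ and $\alpha,\beta\in\D(V\times A)$, the \emph{field} $h_{L,\alpha,\beta}\colon V\times A\to[-1,1]$ is given by
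\[
 h_{L,\alpha,\beta}(z):=\frac1r\sum_{j=1}^r\E\,L(Z_1,\dots,Z_{j-1},z,Z'_{j+1},\dots,Z'_r),
\]
where the $Z_l\sim\alpha$ and $Z'_l\sim\beta$ are all independent. We write $\cH(\mu,\nu)$ for the set of fields $h_{L,\mu\otimes x,\nu\otimes g}$, with $L\in\overline\cK$ and arbitrary assignments $x,g$. Finally, let
\[
 e(\mu,\nu):=\sup_{h\in\cH(\mu,\nu)}\int\widehat h\,d(\mu-\nu).
\]
\end{definition}

Since $0\in\overline\cK$, we have $e(\mu,\nu)\ge0$. Replacing $\alpha$ by $\beta$ in one argument at a time shows that
\begin{equation}\label{eq:telescope}
 \int L\,d\alpha^r-\int L\,d\beta^r=r\int h_{L,\alpha,\beta}\,d(\alpha-\beta).
\end{equation}

\begin{theorem}[Test Function Bound]\label{thm:dual}
For all $\mu,\nu\in\D(V)$ we have
\[
 d_\cK(\mu,\nu)\le r\max\{e(\mu,\nu),e(\nu,\mu)\}.
\]
\end{theorem}

\begin{proof}
Fix an assignment $x$. We define a correspondence on the compact convex set $\D(A)^V\times\overline\cK$. Given $(g,L)$, put $h=h_{L,\mu\otimes x,\nu\otimes g}$ and take all pairs $(g',L')$ such that
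\begin{itemize}
\item each $g'(v)$ is supported on the labels $a$ with $h(v,a)=\widehat h(v)$, and
\item $L'$ maximizes $\val_{L'}(\mu,x)-\val_{L'}(\nu,g)$ over $\overline\cK$.
\end{itemize}
Both conditions describe the maximizers of a linear function which depends continuously on $(g,L)$. The correspondence therefore has nonempty convex values and a closed graph. By (F4) it has a fixed point $(g,L)$. Let $h$ be the associated field. The second condition and \eqref{eq:telescope} give
\[
 \max_{K\in\cK}|\val_K(\mu,x)-\val_K(\nu,g)|
 =\val_L(\mu,x)-\val_L(\nu,g)
 =r\int h\,d(\mu\otimes x)-r\int h\,d(\nu\otimes g).
\]
The first integral is at most $\int\widehat h\,d\mu$. By the first condition, the second integral equals $\int\widehat h\,d\nu$. Thus every point of $\Pi_\cK(\mu)$ is within $r\,e(\mu,\nu)$ of $\Pi_\cK(\nu)$. Exchanging $\mu$ and $\nu$ completes the proof.
\end{proof}

\section{Sampling}\label{sec:sampling}

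We want to apply Theorem~\ref{thm:dual} to $\mu_S$ and $\mu$. The fields depend on $S$, so we first place them in a larger class which treats $S$ and a second sample symmetrically.

\subsection{Averaging Classes}

\begin{definition}[Averaging Class]
Let $(\Omega,\pi)$ be a finite probability space, $B$ a set of size $N\ge2$, and $\kappa\colon V\times A\times\Omega\times B\to[-1,1]$ a function. The functions
\[
 f_\xi(v,a):=\sum_{\omega\in\Omega}\pi(\omega)\sum_{b\in B}\xi(\omega)(b)\,\kappa(v,a,\omega,b),
 \qquad \xi\colon\Omega\to\D(B),
\]
form an \emph{averaging class of width $N$}.
\end{definition}

Our estimates will depend on the width, but not on the size of $\Omega$.

\begin{lemma}[Symmetric Envelope]\label{lem:envelope}
Let $\mu\in\D(V)$. For all $S,S'\in V^k$ there is an averaging class $\cF(S,S')$ of width $2|\cK|(3q)^r$ with the following properties.
\begin{enumerate}
\item It contains $\cH(\mu_S,\mu)$ and $\cH(\mu,\mu_S)$.
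\item For every $t\in[k]$, it is unchanged when $s_t$ and $s'_t$ are exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
A point $\omega$ consists of a uniform position $j\in[r]$, uniform indices $i_1,\dots,i_r\in[k]$ and variables $v_1,\dots,v_r\sim\mu$, all independent. An element $b$ consists of a sign, a payoff $K\in\cK$, selectors $c_1,\dots,c_r\in\{1,2,3\}$ and labels $a_1,\dots,a_r\in A$. Let $u_l$ be $s_{i_l}$, $s'_{i_l}$ or $v_l$, according to whether $c_l$ is $1$, $2$ or $3$. With the sign given by $b$, we put
\[
 \kappa(v,a,\omega,b):=\pm K\bigl((u_1,a_1),\dots,(u_{j-1},a_{j-1}),(v,a),(u_{j+1},a_{j+1}),\dots,(u_r,a_r)\bigr).
\]

To obtain the field $h_{L,\mu_S\otimes x,\mu\otimes g}$, let $\xi(\omega)$ make the following independent choices. The signed payoff is drawn according to a convex combination representing $L$. For $l<j$ we take $c_l=1$ and $a_l\sim x(s_{i_l})$. For $l\ge j$ we take $c_l=3$ and $a_l\sim g(v_l)$. The fields in $\cH(\mu,\mu_S)$ are obtained in the same way, with the roles of the selectors $1$ and $3$ reversed.

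Exchanging $s_t$ and $s'_t$ has the same effect on $\kappa$ as exchanging the selector values $1$ and $2$ for all $l$ with $i_l=t$. For each $\omega$ this is a permutation of $B$. Since $\xi(\omega)$ is arbitrary, the class does not change.
\end{proof}

For a class $\cF$ of functions on $V\times A$ and a sequence $T=(t_1,\dots,t_k)$ in $V$, we consider the Rademacher average
\[
 R(\cF,T):=\E\sup_{f\in\cF}\frac1k\sum_{i=1}^k\zeta_i\widehat f(t_i).
\]

\begin{lemma}[Symmetrization]\label{lem:symm}
Suppose that $R(\cF,T)\le\rho$ for all $T\in V^k$ and all averaging classes $\cF$ of width $2|\cK|(3q)^r$. Then a $k$-sample $S$ from $\mu$ satisfies $\E\,d_\cK(\mu_S,\mu)\le4r\rho$.
\end{lemma}

\begin{proof}
Let $S'$ be an independent $k$-sample. For fixed $S$ and $h\in\cH(\mu_S,\mu)$ we have $\int\widehat h\,d\mu=\E_{S'}\int\widehat h\,d\mu_{S'}$, and $h$ belongs to $\cF(S,S')$ for every $S'$. Hence
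\[
 \E\,e(\mu_S,\mu)\le\E\sup_{f\in\cF(S,S')}\frac1k\sum_{i=1}^k\bigl(\widehat f(s_i)-\widehat f(s'_i)\bigr).
\]
Exchanging $s_i$ and $s'_i$ preserves both the law of $(S,S')$ and the class $\cF(S,S')$. We may therefore multiply the $i$-th summand by $\zeta_i$ without changing the expectation. Splitting the supremum bounds the result by
\[
 \E\,R(\cF(S,S'),S)+\E\,R(\cF(S,S'),S')\le2\rho.
\]
The same argument gives $\E\,e(\mu,\mu_S)\le2\rho$. Both quantities are nonnegative, so their maximum is at most their sum. The claim now follows from Theorem~\ref{thm:dual}.
\end{proof}

\subsection{Two Bounds for Rademacher Averages}
The first bound has the optimal dependence on $k$.

\begin{lemma}[Small Alphabets]\label{lem:gauss}
Every averaging class $\cF$ of width $N$ satisfies $R(\cF,T)\le2\sqrt{q\ln N/k}$.
\end{lemma}

\begin{proof}
Let $\gamma_i$ and $\gamma_{i,a}$ be independent standard Gaussian variables. Since $\gamma_i$ has the law of $\zeta_i|\gamma_i|$ and $\E|\gamma_i|\ge1/\sqrt2$, Jensen's inequality gives
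\[
 kR(\cF,T)\le\sqrt2\ \E\sup_f\sum_i\gamma_i\widehat f(t_i).
\]
For any $f,f'$ we have $\sum_i(\widehat f(t_i)-\widehat{f'}(t_i))^2\le\sum_{i,a}(f(t_i,a)-f'(t_i,a))^2$. So (F2) yields
\begin{equation}\label{eq:compare}
 \E\sup_{f\in\cF}\sum_i\zeta_i\widehat f(t_i)\le\sqrt2\ \E\sup_{f\in\cF}\sum_{i,a}\gamma_{i,a}f(t_i,a).
\end{equation}
This inequality holds for every bounded class. For an averaging class, the supremum on the right can be taken separately for each $\omega$, and it equals
\[
 \sum_\omega\pi(\omega)\max_{b\in B}\sum_{i,a}\gamma_{i,a}\kappa(t_i,a,\omega,b).
\]
Each innermost sum is a centered Gaussian variable of variance at most $kq$. By (F1) the expectation is at most $\sqrt{2kq\ln N}$.
\end{proof}

For large alphabets we use covering numbers with respect to the seminorm
\[
 \|f\|_T:=\Bigl(\frac1k\sum_{i=1}^k\max_{a\in A}f(t_i,a)^2\Bigr)^{1/2}.
\]

\begin{lemma}[Covering]\label{lem:cover}
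Let $\cF$ be an averaging class of width $N$ and let $0<\delta\le1$. Then $\cF$ has a $\delta$-net for $\|\cdot\|_T$ with at most $\exp(67\,\delta^{-2}\ln q\,\ln N)$ elements.
\end{lemma}

\begin{proof}
Let $f_{\xi_1},\dots,f_{\xi_P}$ have pairwise distances greater than $\delta$, and put $m=\lceil64\,\delta^{-2}\ln q\rceil$. Draw $\omega_1,\dots,\omega_m$ independently from $\pi$. Given these points, draw $b_{p,l}\sim\xi_p(\omega_l)$ independently for $p\in[P]$ and $l\in[m]$, and set
\[
 \widetilde f_p(v,a):=\frac1m\sum_{l=1}^m\kappa(v,a,\omega_l,b_{p,l}).
\]
For fixed $p,v,a$ this is an average of $m$ independent variables in $[-1,1]$ with mean $f_{\xi_p}(v,a)$. By (F3) and a union bound over the labels,
\[
 \E\max_a\bigl(\widetilde f_p(v,a)-f_{\xi_p}(v,a)\bigr)^2
 \le\int_0^\infty\min\{1,2qe^{-ms/2}\}\,ds
 =\frac{2(1+\ln 2q)}m\le\frac{8\ln q}m\le\frac{\delta^2}8.
\]
Markov's inequality shows that $\|\widetilde f_p-f_{\xi_p}\|_T\le\delta/2$ with probability at least $1/2$. So there is an outcome in which this holds for at least $P/2$ indices $p$.

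The points $\omega_l$ are common to all $p$. Two of these indices must therefore have different sequences $(b_{p,l})_l$, since otherwise the corresponding functions would be within $\delta$ of each other. Hence $P\le2N^m$, and
\[
 \ln P\le(m+1)\ln N\le67\,\delta^{-2}\ln q\,\ln N.
\]
A maximal family with pairwise distances greater than $\delta$ is a $\delta$-net.
\end{proof}

\begin{lemma}[Large Alphabets]\label{lem:chain}
Let $\cF$ be an averaging class of width $N$. If $\sqrt{\ln q\,\ln N/k}\le\eta\le1/2$, then $R(\cF,T)\le51\,\eta\log_2(2/\eta)$.
\end{lemma}

\begin{proof}
Let $J=\lceil\log_2(1/\eta)\rceil$. For $f\in\cF$ and $j\in[J]$, let $f_j$ be a point nearest to $f$ in the $2^{-j}$-net of Lemma~\ref{lem:cover}, and let $f_0=0$. Since $\|f\|_T\le1$, we have $\|f_j-f_{j-1}\|_T\le3\cdot2^{-j}$ for all $j\in[J]$. As $f$ varies, the pair $(f_j,f_{j-1})$ takes at most $\exp(134\cdot4^jk\eta^2)$ values. By (F1),
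\[
 \E\sup_f\frac1k\sum_i\zeta_i\bigl(\widehat{f_j}(t_i)-\widehat{f_{j-1}}(t_i)\bigr)
 \le\frac{3\cdot2^{-j}}{\sqrt k}\sqrt{268\cdot4^jk\eta^2}\le50\eta.
\]
The remainder satisfies $\frac1k\sum_i|\widehat f(t_i)-\widehat{f_J}(t_i)|\le\|f-f_J\|_T\le\eta$. Summing over $j$ gives $R(\cF,T)\le(50J+1)\eta$, and $1\le J\le\log_2(2/\eta)$.
\end{proof}

\subsection{The Sampling Theorem}
We can now combine these estimates.

\begin{theorem}[Sampling of Profiles]\label{thm:sampling}
Let $S$ be a $k$-sample from $\mu$ and put $\ell=r\ln q+\ln|\cK|$.
\begin{enumerate}
\item We have $\E\,d_\cK(\mu_S,\mu)\le16\,r\sqrt{q\ell/k}$.
\item If $2\sqrt{\ell\ln q/k}\le\eta\le1/2$, then $\E\,d_\cK(\mu_S,\mu)\le204\,r\,\eta\log_2(2/\eta)$.
\item The distance exceeds its mean by $t$ with probability at most $\exp(-kt^2/(2r^2))$.
\end{enumerate}
In particular, for $0<\varepsilon\le1/2$ we have $\E\,d_\cK(\mu_S,\mu)\le\varepsilon/3$ whenever
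\begin{equation}\label{eq:size}
 k\ge C\,\frac{r^2\ell}{\varepsilon^2}\,\min\bigl\{q,\ \ln q\cdot\ln^2(r/\varepsilon)\bigr\}.
\end{equation}
\end{theorem}

\begin{proof}
The width $N=2|\cK|(3q)^r$ satisfies $\ln N\le4\ell$. So (1) and (2) follow from Lemma~\ref{lem:symm} together with Lemmas~\ref{lem:gauss} and~\ref{lem:chain}. By \eqref{eq:tv} and the triangle inequality, changing one entry of $S$ changes the distance by at most $2r/k$. Thus (3) follows from (F3).

For the last claim, use (1) if the minimum in \eqref{eq:size} is $q$. Otherwise put $u=r/\varepsilon\ge4$ and apply (2) with $\eta=2/(\sqrt C\,u\ln u)$. The resulting bound is
\[
 \frac{408\log_2(\sqrt C\,u\ln u)}{\sqrt C\,\ln u}\ \varepsilon,
\]
which is at most $\varepsilon/3$ for all $u\ge4$ once $C$ is large enough.
\end{proof}

The classical formulation uses a random subset of the variables and deterministic labels. It follows by a coupling.

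\begin{corollary}[Random Subinstances]\label{cor:subset}
Let $0<\varepsilon\le1/2$, and let $k\le|V|$ satisfy \eqref{eq:size} with $\ell=r\ln q$. For every payoff $K$, a uniformly random subset $T\subseteq V$ of size $k$ satisfies
\[
 0\le\E\opt^\circ_K(T)-\opt^\circ_K(V)\le\varepsilon.
\]
\end{corollary}

\begin{proof}
The first inequality is obtained by restricting an optimal labeling of $V$ to $T$.

For the second, let $n=|V|$ and let $\mu$ be uniform. List $T$ in random order as $t_1,\dots,t_k$. Draw an independent $k$-sample from $\mu$, number its distinct values in order of first appearance, and let $\tau(i)$ be the number of its $i$-th entry. Then $S=(t_{\tau(i)})_{i\in[k]}$ is again a $k$-sample from $\mu$.

Condition on the set $T$, and label $S$ according to an optimal labeling of $T$. For distinct $i_1,\dots,i_r$, the numbers $\tau(i_1),\dots,\tau(i_r)$ are distinct with probability at least $1-r^2/(2n)$. In that case $(s_{i_1},\dots,s_{i_r})$ is a uniform tuple of distinct elements of $T$. Hence $\E\opt^\circ_K(S)\ge\E\opt^\circ_K(T)-r^2/n$. Applying Lemma~\ref{lem:round} to $S$ and to $V$ gives
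\[
 \E\opt^\circ_K(T)-\opt^\circ_K(V)\le\E\,d_{\{K\}}(\mu_S,\mu)+3r^2/k\le\varepsilon.\qedhere
\]
\end{proof}

We now return to the cut norm. For a measurable $U\colon[0,1]^2\to[-1,1]$, let $\|U\|_\square$ be the supremum of $|\int_{I\times J}U|$ over measurable sets $I,J$. Given independent uniform points $X_1,\dots,X_k\in[0,1]$, let
\[
 \|U[X]\|_\square:=\frac1{k^2}\max_{I,J\subseteq[k]}\Bigl|\sum_{i\in I,\ j\in J,\ i\ne j}U(X_i,X_j)\Bigr|.
\]

\begin{corollary}[First Sampling Lemma with Optimal Rate]\label{cor:cut}
For every $t>0$, with probability at least $1-e^{-t^2/8}$,
\[
 \bigl|\,\|U[X]\|_\square-\|U\|_\square\,\bigr|\le\frac{C+t}{\sqrt k}.
\]
\end{corollary}

\begin{proof}
First let $U$ be a step function, and take its steps as variables. The diagonal terms contribute at most $1/k$. So Example~\ref{ex:cut} and Theorem~\ref{thm:sampling}(1) bound the expectation of the left-hand side by $C/\sqrt k$. Replacing $U$ by $U'$ changes this expectation by at most $2\|U-U'\|_1$, so the bound extends to all $U$. Changing one $X_i$ changes $\|U[X]\|_\square$ by at most $4/k$, and (F3) gives the claim.
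\end{proof}

The rate is optimal. If $U$ is the indicator function of $[0,1/2]^2$, then $\|U[X]\|_\square$ fluctuates on the scale $k^{-1/2}$ by the central limit theorem.

\begin{example}[Graph Partitions]
An assignment partitions a graph with adjacency matrix $U$ fractionally into $q$ classes. Let $\cK$ consist of the payoffs which map $((u,a),(v,b))$ to $\sigma_{ab}U(u,v)$ or to $\tau_a$, for all choices of signs $\sigma_{ab}$ and $\tau_a$. Then $d_\cK$ controls the $\ell_1$-error in all class sizes and in all normalized edge counts between classes. Since $\ln|\cK|=O(q^2)$, a sample of $O(q^2\ln q\cdot\varepsilon^{-2}\ln^2(2/\varepsilon))$ vertices determines the set of all attainable partition statistics up to an expected error $\varepsilon$.
\end{example}

\section{Lower Bounds}\label{sec:lower}

Two factors $\ln q$ enter Lemma~\ref{lem:cover}, one through the maximum over the labels and one through the width. We show that both are necessary, whatever is done with the sample.

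\begin{definition}[Sample Complexity]
Let $k^*(q,r,\varepsilon)$ be the least $k$ for which there is a randomized procedure with the following property. For all $V$, $\mu$ and $K$, given the instance induced by a $k$-sample from $\mu$, it returns a number within $\varepsilon$ of $\opt_K(\mu)$ with probability at least $2/3$.
\end{definition}

Our hard instance has about $2^{d^2}$ equally good assignments, while its labels have only $2d$ bits.

\begin{definition}[Inner Product Instance]
Let $d\ge4$. A variable is a triple $(x,y,\sigma)$ with $x,y\in\F_2^d$ and $\sigma\colon\F_2^d\to\{-1,1\}$. A label is a pair $(a,b)\in\F_2^d\times\F_2^d$. The payoff is
\[
 K\bigl((x,y,\sigma;a,b),(x',y',\sigma';a',b')\bigr):=\frac{8\,(-1)^{\langle a,b'\rangle+\langle x,y'\rangle}+\sigma(a)}9.
\]
Let $\mu_0$ be the uniform distribution on the variables. For $M\in\mathrm{GL}_d(\F_2)$ and $0<\delta\le1$, let $\mu_{M,\delta}$ have density $1+\delta\sigma(Mx)$ with respect to $\mu_0$.
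\end{definition}

\begin{lemma}[Gap]\label{lem:gap}
We have $\opt_K(\mu_0)\le8/9$ and $\opt_K(\mu_{M,\delta})\ge(8+\delta)/9$.
\end{lemma}

\begin{proof}
The labeling $(a,b)=(Mx,(M^{-1})^{\mathsf T}y)$ preserves all inner products, and $\sigma(Mx)$ has mean $\delta$ under $\mu_{M,\delta}$. This proves the second claim.

For the first, fix an assignment $g$. Draw $(x',y',\sigma';a',b')$ from $\mu_0\otimes g$ and put
\[
 \psi(x,a):=\E\,(-1)^{\langle a,b'\rangle+\langle x,y'\rangle}.
\]
For fixed $a$, these numbers are the Fourier coefficients of the function $y\mapsto\E[(-1)^{\langle a,b'\rangle}\mid y'=y]$. By Parseval's identity, $\sum_x\psi(x,a)^2\le1$. Thus for each $a$ at most one $x$ has $\psi(x,a)>3/4$. If $n_x$ is the number of $a$ with $\psi(x,a)>3/4$, it follows that $\E_x n_x\le1$.

We have $9\val_K(\mu_0,g)\le\E_x\E_\sigma\max_a\bigl(8\psi(x,a)+\sigma(a)\bigr)$. We distinguish three cases for the inner expectation.
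\begin{itemize}
\item If $n_x=0$, the maximum is at most $7$.
\item If $n_x=1$, let $a_0$ be the unique element with $\psi(x,a_0)>3/4$. The maximum is at most $\max\{7,8+\sigma(a_0)\}=8+\sigma(a_0)$, which has mean $8$.
\item If $n_x\ge2$, the maximum is at most $9$.
\end{itemize}
In each case the inner expectation is at most $7+n_x$. Hence $9\val_K(\mu_0,g)\le8$.
\end{proof}

To compare the laws of two samples we use the Cauchy--Schwarz bound
\begin{equation}\label{eq:chi}
 d_{\mathrm{TV}}(P,Q)\le\tfrac12\sqrt{\E_P(dQ/dP)^2-1}.
\end{equation}

\begin{lemma}[Indistinguishability]\label{lem:chi}
Let $P$ be the law of a $k$-sample from $\mu_0$. Let $Q$ be the law of a $k$-sample from $\mu_{M,\delta}$, where $M$ is first drawn uniformly from $\mathrm{GL}_d(\F_2)$. If $k\delta^2\le d^2/200$, then $d_{\mathrm{TV}}(P,Q)<1/5$.
\end{lemma}

\begin{proof}
Under $\mu_0$, the mean of $\sigma(Mx)\sigma(M'x)$ is the probability that $Mx=M'x$, which is $2^{-\rank(M-M')}$. For independent uniform $M,M'$ we therefore have
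\[
 \E_P(dQ/dP)^2=\E\bigl(1+\delta^22^{-\rank(M-M')}\bigr)^k
 \le\E\exp\Bigl(\frac{d^2}{200}\,2^{-\rank(M-M')}\Bigr).
\]
A matrix of rank at most $s$ is a product of a $d\times s$ matrix and an $s\times d$ matrix. Hence at most $2^{d^2/2}$ matrices have rank at most $d/4$. Since $|\mathrm{GL}_d(\F_2)|\ge2^{d^2}/4$, the event $\rank(M-M')\le d/4$ has probability at most $4\cdot2^{-d^2/2}$. Using $d\ge4$ and $d^22^{-d/4}\le19$, we obtain
\[
 \E_P(dQ/dP)^2\le4\cdot2^{-d^2/2}e^{d^2/200}+e^{19/200}<1.12.
\]
The claim follows from \eqref{eq:chi}.
\end{proof}

\begin{example}[Perfect Subinstances]\label{ex:perfect}
Take $\delta=1$ and $2\le k\le d^2/200$. Under $Q$ every sampled variable has $\sigma(Mx)=1$, so $\opt^\circ_K(S)=1$. By Lemma~\ref{lem:chi}, a $k$-sample from $\mu_0$ also has optimum $1$ with probability at least $4/5$. Yet $\opt_K(\mu_0)\le8/9$. As the alphabet has size $q=4^d$, this happens for samples of size $c\ln^2q$.
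\end{example}

With these lemmas we obtain the result announced in the introduction.

\begin{theorem}[Sample Complexity of Dense Constraint Problems]\label{thm:main}
For all $q,r\ge2$ and $0<\varepsilon\le1/20$,
\[
 c\,\frac{\ln^2 q}{\varepsilon^2}\ \le\ k^*(q,r,\varepsilon)\ \le\
 C\,\frac{r^3}{\varepsilon^2}\,\min\bigl\{q\ln q,\ \ln^2 q\cdot\ln^2(r/\varepsilon)\bigr\}.
\]
The upper bound is achieved by returning $\opt_K(\mu_S)$.
\end{theorem}

\begin{proof}
The upper bound follows from Lemma~\ref{lem:round}, Theorem~\ref{thm:sampling} with $\cK=\{K\}$, and Markov's inequality.

For the lower bound, note that we can increase the arity by adding ignored arguments and enlarge the alphabet by duplicating a label. Neither operation changes the optimum.

Suppose that $q\ge256$. Put $d=\lfloor\log_4q\rfloor$ and $\delta=20\varepsilon$. By Lemma~\ref{lem:gap}, the optimum for each $\mu_{M,\delta}$ exceeds $8/9+2\varepsilon$. The output of a correct procedure is thus at most $8/9+\varepsilon$ with probability at least $2/3$ under $P$, and with probability at most $1/3$ under $Q$. Hence $d_{\mathrm{TV}}(P,Q)\ge1/3$. By Lemma~\ref{lem:chi}, this forces $k>d^2/(200\delta^2)\ge c\,\varepsilon^{-2}\ln^2q$.

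If $q<256$, it suffices to show that $k\ge c\,\varepsilon^{-2}$. Let $V=\{0,1\}$, and let the payoff be the first variable, regardless of the labels. Then $\opt_K(\mu)=\mu(1)$. Let $P$ and $Q$ be the laws of $k$-samples for $\mu(1)=1/2$ and $\mu(1)=1/2+3\varepsilon$. Then $\E_P(dQ/dP)^2=(1+36\varepsilon^2)^k$. For $k\le1/(400\varepsilon^2)$, inequality \eqref{eq:chi} gives $d_{\mathrm{TV}}(P,Q)<1/5$, and we conclude as before.
\end{proof}

\section{Binary Constraints with Arbitrary Weights}\label{sec:weights}

So far, errors were measured relative to the number of all tuples of variables, which is too coarse for a sparse instance. For binary constraints the same method gives a bound which adapts to the weights.

Let $K_{uv}\colon A\times A\to\R$ be given for $u,v\in V$, with $K_{uu}=0$ and $K_{uv}(a,b)=K_{vu}(b,a)$. Put $w_{uv}=\max_{a,b}|K_{uv}(a,b)|$. For $T\subseteq V$ let
\[
 \mathrm{OPT}(T):=\max_{x\colon T\to A}\ \sum_{u,v\in T}K_{uv}(x_u,x_v).
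\]

\begin{theorem}[Weighted Subsampling]\label{thm:weights}
Let $T$ contain each variable independently with probability $p\in(0,1]$. Then
\[
 0\le\frac{\E\,\mathrm{OPT}(T)}{p^2}-\mathrm{OPT}(V)
 \le9\sqrt{\frac{q\ln(q+1)}p}\ \sum_{u\in V}\Bigl(\sum_{v\in V}w_{uv}^2\Bigr)^{1/2}.
\]
\end{theorem}

\begin{proof}
The first inequality follows by restricting an optimal labeling of $V$.

For the second, fix $T$ and an optimal labeling $x$ of $T$. Let $\alpha$ be the measure on $V\times A$ which gives mass $1/p$ to each point $(u,x_u)$ with $u\in T$. For an assignment $g$, put $\beta(u,b)=g(u)(b)$ and
\[
 h(v,a):=\sum_{u,b}K_{vu}(a,b)\,(\alpha+\beta)(u,b).
\]
By (F4) we can choose $g$ so that each $g(v)$ is supported on the maximizers of $h(v,\cdot)$.

The quadratic form with coefficients $K_{uv}(a,b)$ takes the value $p^{-2}\mathrm{OPT}(T)$ at $\alpha$. Since $K_{uu}=0$, its value at $\beta$ is the expected payoff of independent labels drawn from $g$, which is at most $\mathrm{OPT}(V)$. By symmetry, the difference of the two values is $\int h\,d(\alpha-\beta)$. Therefore
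\begin{equation}\label{eq:weighted}
 p^{-2}\mathrm{OPT}(T)-\mathrm{OPT}(V)\le\sum_{v\in V}\bigl(p^{-1}\mathbf 1_T(v)-1\bigr)\widehat h(v).
\end{equation}

Let $T'$ be an independent copy of $T$, and put $m_u=1+p^{-1}\mathbf 1_{T\cup T'}(u)$. Let $\cF$ consist of the functions
\[
 f(v,a)=\sum_um_u\sum_b\xi_u(b)K_{vu}(a,b),
 \qquad \xi_u\ge0,\quad\sum_b\xi_u(b)\le1.
\]
This class depends only on $T\cup T'$, and it contains $h$ for every $T'$. Since $\E\,\mathbf 1_{T'}(v)=p$, the expectation of the right-hand side of \eqref{eq:weighted} is at most
\begin{equation}\label{eq:ghost}
 p^{-1}\,\E\sup_{f\in\cF}\sum_v\bigl(\mathbf 1_T(v)-\mathbf 1_{T'}(v)\bigr)\widehat f(v).
\end{equation}

Condition on $T\cup T'$ and on the symmetric difference $Y$ of $T$ and $T'$. The coefficients in \eqref{eq:ghost} then vanish outside $Y$ and are independent uniform signs on $Y$. By \eqref{eq:compare} and (F1), the conditional expectation of the supremum is at most
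\[
 \sqrt2\sum_um_u\,\E\max\Bigl\{0,\ \max_b\sum_{v\in Y,\,a\in A}\gamma_{v,a}K_{vu}(a,b)\Bigr\}
 \le2\sqrt{q\ln(q+1)}\sum_um_u\Bigl(\sum_{v\in Y}w_{uv}^2\Bigr)^{1/2}.
\]
As $w_{uu}=0$, the last sum over $v$ is independent of $m_u$. Moreover $\E m_u\le3$, and each $v$ lies in $Y$ with probability at most $2p$. Jensen's inequality now bounds \eqref{eq:ghost} by the claimed expression, with the constant $6\sqrt2<9$.
\end{proof}

\begin{example}[Sparse Graphs]
Suppose that the constraints are bounded by $1$ and lie on the edges of a graph with $n$ vertices and average degree $\Delta$. The sum over $u$ in Theorem~\ref{thm:weights} is then at most $n\sqrt\Delta$. After division by $n\Delta$, the bias is at most $9\sqrt{q\ln(q+1)/(p\Delta)}$. For Max-Cut it thus suffices to take $p\Delta\ge C\varepsilon^{-2}$, whatever the size of the graph.
\end{example}

\section{Conclusion, Related and Future Work}\label{sec:conclusion}

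For fixed arity and alphabet, estimating the optimum of a dense constraint problem needs no more variables, up to a constant factor, than estimating the value of a single assignment. A growing alphabet costs a factor of order $\log^2q$. In both regimes the simplest estimator is optimal.

\subsection{Related Work}
Goldreich, Goldwasser and Ron \cite{GGR98} showed that Max-Cut and other partition problems can be estimated from a sample of constant size. Frieze and Kannan \cite{FK99} obtained such results from cut decompositions. The bound $O(\varepsilon^{-4}\log(1/\varepsilon))$ for Boolean constraints of fixed arity is due to Alon, Fernandez de la Vega, Kannan and Karpinski \cite{AFKK03}. Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi \cite{BCLSV08} adapted their method to prove the sampling lemma with rate $k^{-1/4}$; see also \cite[Chapter~10]{Lov12}. For partitions into many classes, Shapira and Stagni \cite{SS24} gave bounds which are polynomial in the number of classes.

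Two papers are closest to our upper bound. Rudelson and Vershynin \cite{RV07} used symmetrization and Gaussian comparison to bound the cut norm of a random submatrix. Their estimate contains the same sum of column norms as Theorem~\ref{thm:weights}, but its main term carries a constant factor. Combined with cut decompositions, it gives a sample of size $O(\varepsilon^{-4})$ for binary constraints. Mathieu and Schudy \cite{MS08} reached $O(\varepsilon^{-4})$ by analyzing a greedy algorithm. Extending an assignment by best responses is central both to their work and to \cite{GGR98}. Theorem~\ref{thm:dual} performs all these responses at once.

Subsampling in sparser graphs was studied by Feige and Schechtman \cite{FS02}, by Barak, Hardt, Holenstein and Steurer \cite{BHHS11}, and by Bhaskara, Daruki and Venkatasubramanian \cite{BDV18}. Barak et al.\ also allow large alphabets, and Aaronson, Impagliazzo and Moshkovitz \cite{AIM14} apply their theorem to free games. A sample size of $\varepsilon^{-O(1)}\log q$ is sometimes quoted in this context. Example~\ref{ex:perfect} shows that for arbitrary payoffs the dependence on $q$ has to be $\log^2q$.

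The probabilistic techniques in our proofs are established ones. Enlarging a data-dependent class to one defined on a double sample is known in learning theory, see Foster et al.\ \cite{FGK19} and the references there. The comparison \eqref{eq:compare} follows Bartlett and Mendelson \cite{BM02}. Lemma~\ref{lem:cover} is a variant of Maurey's empirical method \cite{Pis81}, and Lemma~\ref{lem:chain} is Dudley's chaining argument \cite{Dud67}. Lemma~\ref{lem:chi} uses Ingster's second moment method for mixtures \cite{IS03}.

\subsection{Future Work}
We have not determined the exact order of $k^*(q,r,\varepsilon)$ when $q$ and $1/\varepsilon$ grow together. The remaining factor $\log^2(1/\varepsilon)$ arises only in Lemma~\ref{lem:chain}. A bound $R(\cF,T)\le C\sqrt{\ln q\,\ln N/k}$ for averaging classes would remove it.

We have also made no attempt to optimize the factor $r^3$. Finally, it would be useful to have a version of Theorem~\ref{thm:weights} for higher arities, and one with a polylogarithmic dependence on the alphabet.

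\begin{thebibliography}{BCLSV08}

\bibitem[AFKK03]{AFKK03} N.~Alon, W.~Fernandez de la Vega, R.~Kannan, and M.~Karpinski. Random sampling and approximation of MAX-CSPs. \emph{J. Comput. System Sci.} 67, 2003.

\bibitem[AIM14]{AIM14} S.~Aaronson, R.~Impagliazzo, and D.~Moshkovitz. AM with multiple Merlins. In \emph{Proc. CCC}, 2014.

\bibitem[BCLSV08]{BCLSV08} C.~Borgs, J.~Chayes, L.~Lov\'asz, V.~T. S\'os, and K.~Vesztergombi. Convergent sequences of dense graphs I: Subgraph frequencies, metric properties and testing. \emph{Adv. Math.} 219, 2008.

\bibitem[BDV18]{BDV18} A.~Bhaskara, S.~Daruki, and S.~Venkatasubramanian. Sublinear algorithms for MAXCUT and correlation clustering. In \emph{Proc. ICALP}, 2018.

\bibitem[BHHS11]{BHHS11} B.~Barak, M.~Hardt, T.~Holenstein, and D.~Steurer. Subsampling mathematical relaxations and average-case complexity. In \emph{Proc. SODA}, 2011.

\bibitem[BM02]{BM02} P.~Bartlett and S.~Mendelson. Rademacher and Gaussian complexities: Risk bounds and structural results. \emph{J. Mach. Learn. Res.} 3, 2002.

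\bibitem[Dud67]{Dud67} R.~M. Dudley. The sizes of compact subsets of Hilbert space and continuity of Gaussian processes. \emph{J. Funct. Anal.} 1, 1967.

\bibitem[FGK+19]{FGK19} D.~Foster, S.~Greenberg, S.~Kale, H.~Luo, M.~Mohri, and K.~Sridharan. Hypothesis set stability and generalization. In \emph{Proc. NeurIPS}, 2019.

\bibitem[FK99]{FK99} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19, 1999.

\bibitem[FS02]{FS02} U.~Feige and G.~Schechtman. On the optimality of the random hyperplane rounding technique for MAX CUT. \emph{Random Structures Algorithms} 20, 2002.

\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{J. ACM} 45, 1998.

\bibitem[IS03]{IS03} Yu.~I. Ingster and I.~A. Suslina. \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer, 2003.

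\bibitem[Kak41]{Kak41} S.~Kakutani. A generalization of Brouwer's fixed point theorem. \emph{Duke Math. J.} 8, 1941.

\bibitem[Lov12]{Lov12} L.~Lov\'asz. \emph{Large Networks and Graph Limits}. American Mathematical Society, 2012.

\bibitem[MS08]{MS08} C.~Mathieu and W.~Schudy. Yet another algorithm for dense max cut: Go greedy. In \emph{Proc. SODA}, 2008.

\bibitem[Pis81]{Pis81} G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

\bibitem[RV07]{RV07} M.~Rudelson and R.~Vershynin. Sampling from large matrices: An approach through geometric functional analysis. \emph{J. ACM} 54, 2007.

\bibitem[SS24]{SS24} A.~Shapira and H.~Stagni. A tight bound for testing partition properties. In \emph{Proc. SODA}, 2024.

\bibitem[Ver18]{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

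\end{thebibliography}

\end{document}
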